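\documentclass[oneside,reqno]{amsart}
\usepackage[top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hP}{\widehat{\mathcal{P}}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\FZ}{\mathsf{FZ}}
\newcommand{\bk}{\boldsymbol{\kappa}}
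\newcommand{\bt}{\boldsymbol{t}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title{Integrable deformations of the Riemann hierarchy and the Faber--Zagier relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study integrable deformations of the Riemann hierarchy without assuming non-zero dispersion. For rank-one F-cohomological field theories, this corresponds to dropping invertibility. We show that the first-order integrability conditions are exactly the Faber--Zagier--Pixton relations. We deduce the standard form conjecture of Dubrovin--Liu--Yang--Zhang and classify the strongly nonlinear deformations to all orders. The same relations determine the polynomial invariants of a critical point under volume-preserving maps.
\end{abstract}

\maketitle
\tableofcontents

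\section{{\Large Introduction}}

The double ramification (DR) construction attaches an integrable hierarchy to a cohomological field theory \cite{Bur}. It extends to partial CohFTs \cite{BDGR} and to F-CohFTs \cite{ABLR}. In rank one it produces deformations of the Riemann hierarchy
\[
\frac{\partial u}{\partial \tau_j} = \frac{u^j}{j!}\,\frac{\partial u}{\partial x},\qquad j \geq 0.
\]
Conjectural classifications of such deformations were proposed by Dubrovin, Liu, Yang and Zhang in the tau-symmetric case \cite{DLYZ}, and by Arsie, Lorenzoni and Moro for conservation laws \cite{ALM}. Buryak and Rossi related them to the expectation that DR hierarchies are universal among these deformations \cite{BR}.

The classification results on the two sides share one hypothesis. Borot, Ragni and Rossi proved a Givental--Teleman theorem for F-CohFTs on compact type whose genus one vector $\alpha$ is invertible \cite{BRR}. In rank one, $\alpha$ is proportional to the coefficient of $u_{xxx}$ in the first non-trivial flow, called the dispersion. Hern\'andez Iglesias proved the Hodge universality conjecture of \cite{DLYZ} for non-zero dispersion \cite{HI}. The locus $\alpha = 0$ carries geometric information of its own: relations among $\kappa$-classes are obtained in \cite{BRR} by letting an invertible theory degenerate to it.

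Our aim is to describe the deformations without this hypothesis. Tautological relations then appear in the opposite role, as the conditions for integrability.

Write $u_k$ for the $k$-th derivative of $u$ in $x$. We consider flows $uu_1 + \sum_{n \geq 2} \eps^n Q_n$, where $Q_n \in \C[u_1,u_2,\ldots]$ contains $n + 1$ derivatives. The first non-trivial DR flow of a rank-one F-CohFT with flat unit has this form. Let $\sT_n$ be the space of terms $Q_n$ that preserve integrability to first order, modulo changes of variable. Let $\sT_n^{\tau}$ be the analogous space for tau-symmetric hierarchies. On the geometric side, let $\FZ_g \subset \C[\bk]$ be the span of the Faber--Zagier relations on $\M_g$, and $\FZ_{g,1} \subset \C[\bk,\psi]$ the span of Pixton's relations on $\M_{g,1}$.

\begin{mainthm}
\label{thm:A}
There are explicit isomorphisms
\[
\sT_{2g} \cong \big(\C[\bk,\psi]/\FZ_{g,1}\big)^* \quad (g \geq 1),\qquad\qquad \sT^{\tau}_{2g} \cong \big(\C[\bk]/\FZ_{g}\big)^* \quad (g \geq 2).
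\]
Linear forms on classes of degree $d$ correspond to deformations whose monomials have $g - d$ factors. Furthermore, $\sT_n^{\tau} = 0$ for odd $n$.
\end{mainthm}

The definition of the left-hand sides involves neither curves nor special functions. The Faber--Zagier conjecture, which asserts that $\FZ_g$ contains all relations in $R^*(\M_g)$, thus becomes the equality $\dim R^*(\M_g) = \dim \sT_{2g}^{\tau}$. In particular, universality of DR hierarchies to first order at zero dispersion would imply that conjecture (Corollary~\ref{cor:FZ}).

The first part of \cite[Conjecture 6.1]{DLYZ} predicts a standard form for tau-symmetric deformations in which only even powers of $\eps$ occur. It was reduced in \cite{BR} to the vanishing of the odd coefficients in a more general form. The last statement of Theorem~\ref{thm:A} settles it, with no condition on the dispersion.

\begin{mainthm}
\label{thm:B}
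Every tau-symmetric deformation of the Riemann hierarchy is brought to the standard form of \cite{DLYZ} by a unique normal Miura transformation.
\end{mainthm}

Next we go beyond the first order. Call a flow \emph{strongly nonlinear} if, for each $n$, every monomial of $Q_n$ has at least $\frac{n}{3} + 2$ factors.

\begin{mainthm}
\label{thm:C}
Each integrable flow as above has invariants $\gamma_n \in \C[\bk,\psi]^*$, for $n \geq 2$, which determine it up to Miura transformations. Moreover, the following statements hold.
\begin{enumerate}
\item[(i)] If a flow is integrable modulo $\eps^n$, the values of $\gamma_n$ taken by its integrable extensions modulo $\eps^{n+1}$ form the empty set or a coset of $\sT_n$.
\item[(ii)] The invariants give a bijection from the classes of strongly nonlinear integrable flows to
\[
\prod_{n \geq 2}\ \prod_{0 \leq d \leq \lceil n/2 \rceil - n/3 - 2} \C[\bk,\psi]_d^*.
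\]
\item[(iii)] Consider the tau-symmetric deformations with Hamiltonian $\int \big(\frac{u^3}{6} + \sum_n \eps^n P_n\big)\dd x$, where every monomial of $P_n \in \C[u_1,u_2,\ldots]$ has at least $\frac{n}{3} + 3$ factors. Their classes are in bijection with
\[
\prod_{g \geq 9}\ \prod_{0 \leq 3d \leq g - 9} \C[\bk]_d^*.
\]
\end{enumerate}
\end{mainthm}

At non-zero dispersion there is one tau-symmetric parameter at each even order. By (iii), at zero dispersion the number of free parameters at order $\eps^{2g}$ grows faster than any power of $g$. In particular the second part of \cite[Conjecture 6.1]{DLYZ}, which predicts that there are none, does not hold.

The same computation solves a problem of invariant theory. Let $\mathsf{Inv}_m$ be the ring of polynomials in the Taylor coefficients of a function $H(y_1,\ldots,y_m) = O(|y|^2)$ that are invariant under formal changes of variables with Jacobian $1$. For $m = 2$ these are the polynomial Birkhoff invariants of a Hamiltonian at an equilibrium.

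\begin{mainthm}
\label{thm:D}
For every $m \geq 2$ there is an explicit isomorphism
\[
\mathsf{Inv}_m \cong \C \oplus \bigoplus_{g \geq 1} \Big(\C[\bk,\psi]\big/\big(\FZ_{g,1} + (\psi)\big)\Big)^*.
\]
\end{mainthm}

These results stop short of full universality. We do not solve the equations in Theorem~\ref{thm:C}(i) outside the strongly nonlinear range. We do not show that the hierarchies in (ii) and (iii) come from F-CohFTs, and we do not prove the Faber--Zagier conjecture.

The proofs combine two known ideas. The first is quasi-triviality: a perturbation of the Riemann hierarchy can be removed by a change of variable with poles along $u_1 = 0$, see \cite{LZ,Dub}. The second is that the Faber--Zagier series are expansions of Airy integrals \cite{PPZ,BJP}, and that the relations express regularity at a collision of two critical points. Janda used this to compare the relations coming from different CohFTs \cite{Jan}, and the reduction to such collisions also underlies \cite{Mil}. Theorem~\ref{thm:D} is a close relative of Janda's result. What we add is the step connecting the two ideas. The pole of the trivialising transformation is a meromorphic $1$-form at each critical point of $u(x)$, and integrability can be read from this form.

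Definitions are given in Section~\ref{S2}, and polar parts are studied in Section~\ref{S3}. Theorems~\ref{thm:A}, \ref{thm:B} and \ref{thm:C} are proved in Section~\ref{S4}, and Theorem~\ref{thm:D} in Section~\ref{S5}.

\medskip

\noindent\textbf{Conventions.} The ring $\C[\bk,\psi] = \C[\kappa_1,\kappa_2,\ldots,\psi]$ is graded by $\deg \kappa_k = k$ and $\deg \psi = 1$. Duals are graded duals. We write $\bt \cdot \bk = \sum_{k \geq 1} t_k\kappa_k$.

\section{{\Large Review of integrable deformations and tautological relations}}
\label{S2}

\subsection{Evolutionary equations}

Let $\cA = \C[[u]][u_1,u_2,\ldots]$, with $u_0 = u$ and $\partial = \sum_{k \geq 0} u_{k+1}\frac{\partial}{\partial u_k}$. We grade $\cA$ by $\deg u_k = k$ and indicate the degree by a subscript. A superscript $\circ$ denotes the part independent of $u$. That part has a second grading, the \emph{length}, in which each $u_k$ counts for $1$. We use the same notation after inverting some of the $u_k$.

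For $a,b \in \cA$ put $D_a = \sum_{k \geq 0} (\partial^k a)\frac{\partial}{\partial u_k}$ and $[a,b] = D_a b - D_b a$. This is a Lie bracket. The elements $X_f = f(u)u_1$, for $f \in \C[u]$, commute with each other and satisfy
\begin{equation}
\label{eq:ad}
[X_f,K] = D_{X_f}K - \partial(fK).
\end{equation}

\begin{definition}
A \emph{flow} is a series $Q = X_u + \sum_{n \geq 2} \eps^n Q_n$ with $Q_n \in \cA_{n+1}^{\circ}$. It is \emph{integrable} if, for every $f \in \C[u]$, it commutes with an element of $X_f + \prod_{n \geq 2} \eps^n \cA_{n+1}$. The \emph{Miura transformations} of flows are the maps $e^{\ad M}$ with $M \in \prod_{n \geq 2} \eps^n \cA_n^{\circ}$.
\end{definition}

Linearising these notions gives, for $n \geq 2$,
\[
\sT_n = \big\{a \in \cA_{n+1}^{\circ} \;:\; [X_f,a] \in [X_u,\cA_{n+1}] \text{ for all } f\big\}\big/[X_u,\cA_n^{\circ}].
\]

\subsection{Tau-symmetric deformations}

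Let $\cF = \cA/(\partial\cA \oplus \C)$ be the space of local functionals, with the Poisson bracket $\{F,G\} = \int \frac{\delta F}{\delta u}\,\partial \frac{\delta G}{\delta u}\,\dd x$. Note that $\cF_1 = 0$. Put $h_j^0 = \int \frac{u^{j+2}}{(j+2)!}\dd x$. We write $X_f F$ for the action of $D_{X_f}$ on a functional, so that $\{F,h_j^0\} = X_{u^j/j!}F$. By \eqref{eq:ad}, this action is induced by $\ad X_f$ on densities.

A \emph{special deformation} is a family of commuting functionals $h_j \in h_j^0 + \prod_{n \geq 2}\eps^n\cF_n$ such that $h_1 - h_1^0$ has a density independent of $u$. We need the theory of tau-symmetric deformations only through the following statements.

\begin{theorem}[{\cite[Sections 2 and 3]{BR}}]
\label{thm:BR}
\leavevmode
\begin{enumerate}
\item[(a)] Special deformations are tau-symmetric. Every tau-symmetric deformation is taken to a special one by a normal Miura transformation.
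\item[(b)] The normal Miura transformations preserving the bracket are generated by the time-one maps of the Hamiltonians $\eps^n K$, with $K \in \cF_{n-1}^{\circ}$. They preserve the set of special deformations.
\item[(c)] Every tau-symmetric deformation is taken by a unique normal Miura transformation to a special one with
\[
h_1 = \int\Big(\frac{u^3}{6} + \eps^2 a\,u_1^2 + \sum_{\lambda} \eps^{|\lambda|} a_{\lambda}\,u_{\lambda_1}\cdots u_{\lambda_l}\Big)\dd x,\qquad a,a_{\lambda} \in \C.
\]
The sum ranges over the partitions with $l \geq 2$ parts, $\lambda_1 = \lambda_2$ and $\lambda_l \geq 2$.
\end{enumerate}
\end{theorem}

The form in (c) is called \emph{standard} if $a_{\lambda} = 0$ whenever $|\lambda|$ is odd. Linearisation gives
\[
\sT_n^{\tau} = \big\{P \in \cF_n^{\circ} \;:\; X_f P \in X_u\cF_n \text{ for all } f\big\}\big/X_u\cF_{n-1}^{\circ}.
\]

\subsection{The Faber--Zagier--Pixton relations}

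Set
\[
B_0(\theta) = \sum_{i \geq 0} \frac{(6i)!}{(3i)!(2i)!}\,\theta^i,\qquad B_1(\theta) = \sum_{i \geq 0} \frac{(6i)!}{(3i)!(2i)!}\,\frac{6i+1}{6i-1}\,\theta^i,\qquad B_{a+3} = \theta B_a.
\]
The index of $B_a$ is always a non-negative integer not congruent to $2$ modulo $3$. The same restriction applies to the parts of the partitions $\sigma$ below. Introduce
\[
\Psi(\theta,p) = B_0(\theta) + \sum_{a > 0} p_a B_a(\theta),\qquad \log \Psi = \sum_{k \geq 0} C_k(p)\,\theta^k,\qquad \mathsf{E} = \exp\Big(-\sum_{k \geq 0} C_k(p)\,\kappa_k\,\theta^k\Big).
\]
Note that $C_0 = \log(1 - p_1)$. We define homogeneous polynomials of degree $d$ by
\begin{align*}
\sR_{g,d}(\sigma) &= [\theta^d p^{\sigma}]\,\mathsf{E} && \text{with } \kappa_0 = 2g - 2,\\
\sR_{g,d}(\sigma,a) &= [\theta^d p^{\sigma}]\,\mathsf{E}\,B_a(\theta\psi) && \text{with } \kappa_0 = 2g - 1.
\end{align*}

\begin{definition}
The space $\FZ_{g,1}$ is spanned by the $\sR_{g,d}(\sigma,a)$ such that
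\begin{equation}
\label{eq:range}
3d - g - 1 - |\sigma| - a \in 2\mathbb{Z}_{\geq 0}.
\end{equation}
The space $\FZ_g$ is spanned by the $\sR_{g,d}(\sigma)$ satisfying \eqref{eq:range} with $a = 0$.
\end{definition}

The elements of $\FZ_g$ vanish in the Chow ring of $\M_g$ \cite{PP}. The elements of $\FZ_{g,1}$ are the restrictions to $\M_{g,1}$ of the relations conjectured in \cite{Pix12} and proved in cohomology in \cite{PPZ}. These vanishing results are not used in the proofs of Theorems~\ref{thm:A}--\ref{thm:D}.

\section{{\Large Geometry of polar parts}}
\label{S3}

\subsection{Reduction to polar parts}

We set
\[
\cB = \cA[u_1^{-1}],\qquad \cP = \cB/\cA,\qquad \hP = \cP[u_2^{-1}],\qquad \cN = \hP/\cP.
\]
The operators $\partial$ and $\ad X_f$ act on all these spaces. An element is \emph{invariant} if it is killed by every $\ad X_f$. For $n \geq 2$ we put $\cG_n = \cB_n/\partial\cB_{n-1}$.

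\begin{lemma}
\label{lem:inj}
The operator $\partial$ is injective on $\cP$, on $\cN$ and on $\cN[u_3^{-1}]/\cN$.
\end{lemma}

\begin{proof}
For $r = 1,2,3$, the $r$-th of these spaces is free over $\C[[u]][u_{r+1},u_{r+2},\ldots]$. A basis is formed by the monomials in $u_1,\ldots,u_r$ whose exponents are all negative. The only term of $\partial$ that lowers the exponent of $u_r$ is $u_{r+1}\frac{\partial}{\partial u_r}$, and this term is injective.
\end{proof}

In particular $\cF_n$ embeds in $\cG_n$, with quotient $(\cP/\partial\cP)_n$. Observe also that if $b \in \cB$ has positive degree and $\partial b$ is independent of $u$, then so is $b$, because $\partial b/\partial u$ lies in the kernel of $\partial$. Hence $\cG_n^{\circ} = \cB_n^{\circ}/\partial\cB_{n-1}^{\circ}$ is a subspace of $\cG_n$, and likewise for $\cF_n^{\circ}$.

The next lemma is the form of quasi-triviality that we need, compare \cite{LZ}.

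\begin{lemma}
\label{lem:hod}
For $n \geq 2$, the maps $\ad X_u : \cB_n \to \cB_{n+1}$ and $X_u : \cG_n \to \cG_{n+1}$ are bijective. The same holds for the parts independent of $u$.
\end{lemma}

\begin{proof}
Put $v_k = (u_1^{-1}\partial)^k(u_1^{-1})$ for $k \geq 0$. These elements have degree $-1$, and $\cB = \C[[u]][v_0^{\pm 1},v_1,v_2,\ldots]$. The derivation $E = D_{X_u} - u\partial$ satisfies $E(u) = 0$, $E(u_1) = u_1^2$ and $[E,\partial] = u_1\partial$. So it commutes with $u_1^{-1}\partial$, and therefore $E = -\frac{\partial}{\partial v_0}$. In a monomial of degree $k$ the exponent of $v_0$ is at most $-k$. Thus $E : \cB_k \to \cB_{k+1}$ is bijective for $k \geq 1$. The claims follow from the identities
\begin{equation}
\label{eq:E}
[X_u,K] = u_1\,E(K/u_1),\qquad [X_u,\partial b] = \partial(Eb),
\end{equation}
which are consequences of \eqref{eq:ad}.
\end{proof}

\begin{proposition}
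\label{prop:red}
For $n \geq 2$, the map $K \mapsto [X_u,K]$ identifies the invariant elements of $\cP_n^{\circ}$ with $\sT_n$. For $n \geq 3$, it identifies with $\sT_n^{\tau}$ the elements of $(\cP^{\circ}/\partial\cP^{\circ})_{n-1}$ whose image in $\cP/\partial\cP$ is invariant.
\end{proposition}

\begin{proof}
Any $a \in \cA_{n+1}^{\circ}$ equals $[X_u,K]$ for a unique $K \in \cB_n^{\circ}$, and then $[X_f,a] = [X_u,[X_f,K]]$. Since $\ad X_u$ is injective on $\cB_{n+1}$, this lies in $[X_u,\cA_{n+1}]$ if and only if $[X_f,K] \in \cA$. Conversely, if $K \in \cB_n^{\circ}$ is invariant modulo $\cA$, then $[X_u,K] \in \cA_{n+1}^{\circ}$. The trivial deformations correspond to $K \in \cA_n^{\circ}$.

For functionals the argument is the same, once we know that $\cF_n \cap \cG_n^{\circ} = \cF_n^{\circ}$. To see this, suppose that $\partial b \in \cP^{\circ}$ with $b \in \cP$. Lemma~\ref{lem:inj} gives $\partial b/\partial u = 0$, so $\cP^{\circ}/\partial\cP^{\circ}$ embeds in $\cP/\partial\cP$.
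\end{proof}

\subsection{One critical point}
\label{sec:one}

Let $\cO = \C[[u]][u_2^{\pm 1},u_3,\ldots]$. Consider the universal function with a non-degenerate critical point at $x = 0$,
\[
U(x) = u + H(x),\qquad H(x) = \sum_{k \geq 2} u_k\frac{x^k}{k!},\qquad \Delta = u_2.
\]
There is a unique coordinate $w = x + O(x^2)$ such that $H = \Delta w^2/2$. Splitting $x$ into its even and odd parts in $w$, we write
\begin{equation}
\label{eq:rs}
x = \sum_{j \geq 1} s_j H^j + w\Big(1 + \sum_{j \geq 1} r_j H^j\Big).
\end{equation}
This is a triangular change of variables, so $\cO = \C[[u]][\Delta^{\pm 1},r_1,s_1,r_2,s_2,\ldots]$. The elements $\Delta$, $r_j$, $s_j$ have degrees $2$, $0$, $-1$ and lengths $1$, $-j$, $-j$.

Substituting the derivatives of $U$ in $K \in \hP$ gives a polar part
\[
K(U)\,\dd x \equiv \sum_{i \geq 1} K_{(i)}\,\frac{\dd w}{w^i} \mod \cO[[w]]\,\dd w,\qquad K_{(i)} \in \cO.
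\]
The leading term for $K = c\,u_1^{-i}$ is $c\,\Delta^{-i}w^{-i}\dd w$. Hence $K \mapsto (K_{(i)})_{i \geq 1}$ is an isomorphism from $\hP$ to $\bigoplus_{i \geq 1}\cO$. If $K$ has degree $n$, then $K_{(i)}$ has degree $n - i$. If $K \in \hP^{\circ}$ has length $N$, then so does $K_{(i)}$.

\begin{lemma}
\label{lem:res}
The residue $K \mapsto K_{(1)}$ induces an isomorphism $\hP/\partial\hP \to \cO$ and an injection $\cP/\partial\cP \to \cO$. The same holds for the parts independent of $u$.
\end{lemma}

\begin{proof}
The substitution turns $\partial$ into the exterior derivative, which gives the first claim. Injectivity of $\partial$ on $\cN$ means that $\cP \cap \partial\hP = \partial\cP$, which gives the second.
\end{proof}

\begin{lemma}
\label{lem:shear}
For $K \in \hP$ and $f \in \C[u]$ we have
\[
[X_f,K]_{(i)} = -\sum_{j \geq 1} \frac{f^{(j)}(u)}{j!}\,\frac{\partial K_{(i)}}{\partial s_j}.
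\]
In particular, $K$ is invariant if and only if all the $K_{(i)}$ are independent of $s_1,s_2,\ldots$
\end{lemma}

\begin{proof}
Let $\eta^2 = 0$. Put $U_{\eta} = U + \eta f(U)U'$ and $\varphi(x) = x - \eta f(U(x))$, so that $U_{\eta} \circ \varphi = U$. Since $\varphi'(0) = 1$, the function $U_{\eta}$ has a critical point at $\varphi(0)$ with the same value $u$ and the same Hessian $\Delta$. Its coordinate $w$ pulls back under $\varphi$ to that of $U$. The position relative to the new critical point is
\[
\varphi(x) - \varphi(0) = x - \eta\big(f(u + H) - f(u)\big).
\]
By \eqref{eq:rs}, the $r_j$ are unchanged and $s_j$ is shifted by $-\eta f^{(j)}(u)/j!$. On the other hand, \eqref{eq:ad} gives
\[
\varphi^*\big(K(U_{\eta})\,\dd x\big) = \big(K + \eta[X_f,K]\big)(U)\,\dd x.
\]
Comparing the coefficients of $w^{-i}\dd w$ proves the formula. For the last claim, take $f = u,u^2,\ldots$ in turn.
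\end{proof}

We now express the invariants through a Laplace transform. For a form $\beta = \sum_{k \geq 0}\beta_k w^k\dd w$, set
\[
\langle\beta\rangle(z) = \sqrt{\frac{\Delta}{2\pi z}}\int e^{-H/z}\beta = \sum_{j \geq 0}(2j-1)!!\,\beta_{2j}\Big(\frac{z}{\Delta}\Big)^j,
\]
where the integral denotes the formal Gaussian expansion. Define $t_1,t_2,\ldots$ by
\begin{equation}
\label{eq:t}
\exp\Big(-\sum_{k \geq 1} t_k z^k\Big) = \langle\dd x\rangle = 1 + \sum_{j \geq 1}(2j+1)!!\,r_j\Big(\frac{z}{2}\Big)^j.
\end{equation}
Then $\C[r_1,r_2,\ldots] = \C[\bt]$, and $t_k$ has degree $0$ and length $-k$. We identify $\C[\bk]^*$ with $\C[\bt]$ by $\ell \mapsto \ell(e^{\bt\cdot\bk})$.

\begin{corollary}
\label{cor:inv}
Let $g = \lceil n/2\rceil$. The invariant elements of $\hP_n^{\circ}$ are parametrised by $\ell \in \C[\bk,\psi]^*$, in such a way that degree $d$ corresponds to length $g - 1 - d$. For $n = 2g$ the parametrisation is characterised by
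\begin{equation}
\label{eq:ell}
\Res_{x = 0}\ \chi\,K(U)\,\dd x = \Delta^{g-1}\,\ell\big(e^{\bt\cdot\bk}\,\langle\dd\chi\rangle(\psi)\big)\qquad\text{for all } \chi \in \cO[[x]].
\end{equation}
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:shear}, invariance means that $K_{(i)} \in \C[\Delta^{\pm 1},\bt]$. This ring has only even degrees. So the components that may be non-zero are the $K_{(2j+2)}$ for even $n$ and the $K_{(2j+1)}$ for odd $n$, with $j \geq 0$. In both cases the $j$-th one is an arbitrary element of $\Delta^{g-1-j}\C[\bt]$. We write it as $(2j+1)!!\,\Delta^{g-1-j}\,\ell(e^{\bt\cdot\bk}\psi^j)$. Formula \eqref{eq:ell} follows, because $[z^j]\langle\dd\chi\rangle = (2j+1)!!\,\Delta^{-j}\,[w^{2j+1}]\chi$.
\end{proof}

\subsection{Collision of two critical points}

It remains to decide when an element of $\hP$ lies in $\cP$.

\begin{definition}
A \emph{fold} is a polynomial $x(X)$ with $x'(0) \neq 0$. It determines the family $U_{\delta} = X^3/3 - \delta^2X$, which we regard as functions of $x$ near $X = 0$. For $K \in \hP^{\circ}[u_3^{-1}]$ and $\chi \in \C[X]$ we put
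\[
S_K(\chi) = \sum_{\pm}\ \Res_{X = \pm\delta}\ \chi\,K(U_{\delta})\,\dd x.
\]
\end{definition}

This is an even meromorphic function of $\delta$ near $0$. We call it regular if it has no pole at $\delta = 0$.

\begin{proposition}
\label{prop:fold}
Let $K \in \hP^{\circ}$.
\begin{enumerate}
\item[(a)] $K \in \cP^{\circ}$ if and only if $S_K(\chi)$ is regular for all folds and all $\chi$.
\item[(b)] $K \in \cP^{\circ} + \partial\hP^{\circ}$ if and only if $S_K(1)$ is regular for all folds.
\end{enumerate}
\end{proposition}

\begin{proof}
On a fold we have $u_1 = (X^2 - \delta^2)/x'(X)$, and $u_3$ is invertible near $X = \delta = 0$. If $K$ has no $u_2$ in its denominator, then $S_K(\chi)$ is an integral over a fixed small circle, hence regular. Besides, $S_K(1) = 0$ if $K$ is a total derivative. So the conditions are necessary.

For the converses we use the following computation. Consider a non-zero finite sum
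\[
L = \sum_{i,j \geq 1} c_{ij}\,u_1^{-i}u_2^{-j},\qquad c_{ij} \in \C[u_3^{\pm 1},u_4,\ldots].
\]
Let $m$ be the largest value of $2i + j$ that occurs, and $J$ the largest $j$ that occurs with $2i + j = m$. Every finite jet $(u_3,u_4,\ldots)$ with $u_3 \neq 0$ arises from a fold at $X = \delta = 0$. Choose a fold for which the coefficient of this extremal term does not vanish there, and put $X = \delta Y$. On small circles around $Y = \pm 1$ we have
\[
u_1 = \delta^2\,\frac{Y^2 - 1}{x'(0)} + O(\delta^3),\qquad u_2 = \delta\,\frac{2Y}{x'(0)^2} + O(\delta^2).
\]
Hence $L(U_{\delta}) = \delta^{-m}\big(k(Y) + O(\delta)\big)$, where $k$ is a linear combination of the functions $(Y^2-1)^{-i}Y^{-j}$ with $2i + j = m$. The function $k$ has a pole of order exactly $J$ at $Y = 0$, and it is $O(Y^{-J-2})$ at infinity. By the residue theorem, the residues of $Y^{J-1}k(Y)\dd Y$ at $\pm 1$ have a non-zero sum. Therefore
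\begin{equation}
\label{eq:pole}
S_L(X^{J-1}) \text{ has a pole of order } m - J > 0.
\end{equation}

If $K \notin \cP^{\circ}$, then $K$ is congruent modulo $\cP^{\circ}$ to such an $L$. So \eqref{eq:pole} proves (a).

For (b), we work in $\cN^{\circ}[u_3^{-1}]$. There $\partial(c\,u_1^{-i}u_2^{-j})$ equals $-jc\,u_3\,u_1^{-i}u_2^{-j-1}$ plus terms of pole order at most $j$ in $u_2$. So $K$ is congruent modulo total derivatives to an $L$ in which only $j = 1$ occurs. If $S_K(1)$ is regular for all folds, then \eqref{eq:pole} forces $L = 0$. Thus the image of $K$ in $\cN^{\circ}$ is $\partial b$ for some $b \in \cN^{\circ}[u_3^{-1}]$. By Lemma~\ref{lem:inj}, $b$ belongs to $\cN^{\circ}$.
\end{proof}

\subsection{Airy expansions}

We evaluate the quantities of Section~\ref{sec:one} at the critical point $X = \delta$ of a fold, by the classical reduction of \cite{CFU}. At that point $\Delta = 2\delta/x'(\delta)^2$ and $H = \delta\xi^2 + \xi^3/3$, where $\xi = X - \delta$. Put
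\[
I(\beta) = \sqrt{\frac{\delta}{\pi z}}\int e^{-H/z}\beta = x'(\delta)\,\langle\beta\rangle,\qquad \theta = \frac{z}{576\,\delta^3}.
\]

\begin{lemma}
\label{lem:airy}
For $\beta \in \C[X]\,\dd X$ we have $I(\beta) = \sum_a \delta^a\,b_a\,B_a(\theta)$ with $b_a \in \C[\delta^2]$. The value of $b_a$ at $\delta = 0$ is the coefficient of $X^a\dd X$ in $\beta$, multiplied by a non-zero constant.
\end{lemma}

\begin{proof}
The moments of the Gaussian are $(2k-1)!!\,(z/2\delta)^k$. Expanding $e^{-\xi^3/3z}$ gives
\[
I(\dd X) = \sum_{i \geq 0}\frac{(6i-1)!!}{(2i)!\,(3z)^{2i}}\Big(\frac{z}{2\delta}\Big)^{3i} = B_0(\theta).
\]
In $I(\xi\,\dd X)$ the $i$-th term of this sum is multiplied by $-\frac{12i}{6i-1}\,\delta$. Hence $I(X\dd X) = -\delta B_1(\theta)$.

Integration by parts gives $I\big((X^2 - \delta^2)h\,\dd X\big) = z\,I(h'\dd X)$. This reduces any $\beta$ to a combination of $\dd X$ and $X\dd X$ with coefficients in $\C[\delta^2,z]$. At $\delta = 0$ the reduction rule is $X^{k+2} \mapsto kz\,X^{k-1}$. It sends $X^{3j}$ and $X^{3j+1}$ to non-zero multiples of $z^j$ and $z^jX$, and it sends $X^{3j+2}$ to zero. It remains to substitute $z = 576\,\delta^3\theta$.
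\end{proof}

From now on $b_a$ denotes the coefficients of $\dd x$ in Lemma~\ref{lem:airy}, and $c_a$ those of $\dd\chi$. Put $q_a = b_a/b_0$ and $p_a = \delta^aq_a$. Then $I(\dd x) = b_0\Psi(\theta,p)$. Setting $z = 0$ and using \eqref{eq:t}, we get
\begin{equation}
\label{eq:foldt}
x'(\delta) = b_0\,e^{C_0(p)},\qquad \Delta = 2\delta\,b_0^{-2}e^{-2C_0(p)},\qquad t_k = -\frac{C_k(p)}{(576\,\delta^3)^k}.
\end{equation}
Let $\ell$ be a linear form on $\C[\bk,\psi]_d$, respectively on $\C[\bk]_d$. With $\nu = 2^{g-1}576^{-d}$, it follows that
\begin{align}
\Delta^{g-1}\ell\big(e^{\bt\cdot\bk}\langle\dd\chi\rangle(\psi)\big) &= \nu\,b_0^{1-2g}\sum_{\sigma,a}\delta^{\,g-1-3d+|\sigma|+a}\,q^{\sigma}c_a\,\ell\big(\sR_{g,d}(\sigma,a)\big), \label{eq:key1}\\
\Delta^{g-1}\ell\big(e^{\bt\cdot\bk}\big) &= \nu\,b_0^{2-2g}\sum_{\sigma}\delta^{\,g-1-3d+|\sigma|}\,q^{\sigma}\,\ell\big(\sR_{g,d}(\sigma)\big). \label{eq:key0}
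\end{align}
The powers $x'(\delta)^{1-2g}$ and $x'(\delta)^{2-2g}$ account for the two values of $\kappa_0$.

\section{{\Large Classification of integrable deformations}}
\label{S4}

\subsection{Proof of Theorem~\ref{thm:A}}

By Proposition~\ref{prop:red}, $\sT_{2g}$ consists of the invariant elements of $\hP_{2g}^{\circ}$ that lie in $\cP^{\circ}$. Both conditions respect the length. So it suffices to consider the element $K$ attached by Corollary~\ref{cor:inv} to a form $\ell$ of degree $d$. By Proposition~\ref{prop:fold}(a), we must decide when all the $S_K(\chi)$ are regular.

The residue at $X = \delta$ is given by \eqref{eq:ell} and \eqref{eq:key1}. The other residue is obtained by changing the sign of $\delta$. The functions $b_0$, $q_a$ and $c_a$ are even in $\delta$. Thus $S_K(\chi)$ is twice the sum of the terms of \eqref{eq:key1} whose displayed exponent of $\delta$ is even. That exponent is even and negative exactly when \eqref{eq:range} holds. Hence $S_K(\chi)$ is regular if $\ell$ vanishes on $\FZ_{g,1}$.

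Suppose that $\ell$ does not vanish on $\FZ_{g,1}$. Let $m$ be the least value of $|\sigma| + a$ among the pairs satisfying \eqref{eq:range} and $\ell(\sR_{g,d}(\sigma,a)) \neq 0$. The coefficient of the negative power $\delta^{g-1-3d+m}$ in $S_K(\chi)$ is a non-zero multiple of
\[
\sum_{|\sigma| + a = m} q^{\sigma}c_a\,\ell\big(\sR_{g,d}(\sigma,a)\big)\Big|_{\delta = 0}.
\]
By Lemma~\ref{lem:airy}, the values of the $q_a$ and $c_a$ at $\delta = 0$ can be chosen freely. So this coefficient is non-zero for some fold and some $\chi$. This proves the first isomorphism.

We turn to $\sT_n^{\tau}$. It vanishes for $n = 1$, so let $n \geq 3$. We combine Proposition~\ref{prop:red} with Lemmas~\ref{lem:res} and \ref{lem:shear}. They show that the residue embeds $\sT_n^{\tau}$ in the part of degree $n - 2$ of $\C[\Delta^{\pm 1},\bt]$. This part is zero for odd $n$.

For $n = 2g$ this part consists of the functions $\phi = \Delta^{g-1}\ell(e^{\bt\cdot\bk})$ with $\ell \in \C[\bk]^*$. The function $\phi$ is the residue of $K = \phi\,u_2/u_1 \in \hP^{\circ}$. By Lemma~\ref{lem:res}, it comes from $\sT_{2g}^{\tau}$ if and only if $K \in \cP^{\circ} + \partial\hP^{\circ}$. Proposition~\ref{prop:fold}(b), formula \eqref{eq:key0} and the argument above show that this happens exactly when $\ell$ vanishes on $\FZ_g$.

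In both cases $K$ has length $g - 1 - d$, so $[X_u,K]$ has length $g - d$. \qed

\medskip

Let us make the case $d = 0$ explicit. In $\sT_2$ we find $K = -\partial(u_2/u_1)$, which generates the Korteweg--de Vries deformation. In $\sT_{2g}^{\tau}$ we find $K = u_2^g/u_1$, and \eqref{eq:E} gives the deformation
\begin{equation}
\label{eq:ex}
(3g - 2)\int u_2^g\,\dd x.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:B}}

By Theorem~\ref{thm:BR}(a) we may start from a special deformation. Let $n \geq 3$ be odd, and assume that $h_1$ is even in $\eps$ modulo $\eps^n$.

Then each $h_j$ is even modulo $\eps^n$. Indeed, $h_j(\eps) - h_j(-\eps)$ commutes with $h_1$ modulo $\eps^n$. Its first non-zero coefficient below order $n$ would lie in the kernel of $X_u$, which is impossible by Lemma~\ref{lem:hod}.

Let $P_j$ be the coefficient of $\eps^n$ in $h_j$. If $n$ is written as a sum of two positive integers, one of them is odd. So the coefficient of $\eps^n$ in $\{h_1,h_j\} = 0$ reduces to
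\[
\{P_1,h_j^0\} = \{P_j,h_1^0\}.
\]
Hence $P_1$ defines an element of $\sT_n^{\tau} = 0$, that is, $P_1 = \{K,h_1^0\}$ for some $K \in \cF_{n-1}^{\circ}$. With the appropriate sign, the transformation generated by $\pm\eps^nK$ removes $P_1$ and leaves the lower orders unchanged. It is normal by Theorem~\ref{thm:BR}(b).

Repeating this for all odd $n$, we obtain an equivalent special deformation that is even in $\eps$. Let $\Phi$ be the normal Miura transformation that takes it to the form of Theorem~\ref{thm:BR}(c). Changing the sign of $\eps$ in $\Phi$ gives another transformation with the same property. By uniqueness $\Phi$ is even, and so is the resulting $h_1$. This is the standard form. Its uniqueness is part of Theorem~\ref{thm:BR}(c). \qed

\subsection{Proof of Theorem~\ref{thm:C}}

Consider the Lie algebras
\[
\mathfrak{g} = \prod_{n \geq 2}\eps^n\cA_n^{\circ}\quad\subset\quad \mathfrak{g}' = \prod_{n \geq 2}\eps^n\cB_n^{\circ}.
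\]
We identify $\cP^{\circ}$ with the span of the monomials having a negative power of $u_1$. This gives a complement $\mathfrak{p}$ of $\mathfrak{g}$ in $\mathfrak{g}'$.

\medskip

\noindent\textsc{Step 1: The invariants.} By Lemma~\ref{lem:hod} and induction on the order in $\eps$, every flow equals $e^{\ad L}X_u$ for a unique $L \in \mathfrak{g}'$. By another such induction, $e^L = e^Me^K$ for unique $M \in \mathfrak{g}$ and $K = \sum_n \eps^nK_n \in \mathfrak{p}$. Two flows are Miura equivalent if and only if they have the same $K$.

Lemma~\ref{lem:hod} also shows that $e^{\ad L}X_f$ is the only element of $X_f + \prod_{n \geq 2}\eps^n\cB_{n+1}$ commuting with the flow. So the classes of integrable flows correspond to the $K \in \mathfrak{p}$ such that
\begin{equation}
\label{eq:fixed}
e^{\ad K}X_f \in \cA[[\eps]]\qquad\text{for all } f \in \C[u].
\end{equation}
The same holds modulo any power of $\eps$. Let $\gamma_n$ be the element of $\hP_n^{\circ}$ obtained by setting $s_1 = s_2 = \cdots = 0$ in the components of $K_n$. It is invariant, so Corollary~\ref{cor:inv} allows us to regard it as an element of $\C[\bk,\psi]^*$.

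\medskip

\noindent\textsc{Step 2: The recursion.} Suppose that $K_{<n} = \sum_{k < n}\eps^kK_k$ satisfies \eqref{eq:fixed} modulo $\eps^n$. Let $o(f) \in \cP$ be the class of the coefficient of $\eps^n$ in $e^{\ad K_{<n}}X_f$. At order $n$, condition \eqref{eq:fixed} reads
\begin{equation}
\label{eq:rec}
[X_f,K_n] = o(f)\qquad\text{in } \cP, \text{ for all } f.
\end{equation}
We claim that \eqref{eq:rec} has a unique solution in $\hP_n^{\circ}$ for any prescribed $\gamma_n$.

Since $K_{<n}$ is independent of $u$, the components of $o(f)$ have the form
\[
o(f)_{(i)} = \sum_{j \geq 0}\frac{f^{(j)}(u)}{j!}\,o_{ij},\qquad o_{ij} \in \cO^{\circ},
\]
with finitely many non-zero $o_{ij}$. As $X_1 = u_1$ is central, $o_{i0} = 0$. The series $e^{\ad K_{<n}}X_f$ commute with each other and are polynomial below order $n$. Hence $[X_f,o(h)] = [X_h,o(f)]$ in $\cP$ for all $f,h$. By Lemma~\ref{lem:shear}, this says that each form $\sum_j o_{ij}\,\dd s_j$ is closed in the variables $s_j$. The same lemma turns \eqref{eq:rec} into $\partial (K_n)_{(i)}/\partial s_j = -o_{ij}$. The unique solution with the prescribed value at $s = 0$ is
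\begin{equation}
\label{eq:sol}
(K_n)_{(i)} = (\gamma_n)_{(i)} - \int_0^1\sum_{j \geq 1} s_j\,o_{ij}(\lambda s_1,\lambda s_2,\ldots)\,\dd\lambda.
\end{equation}
This proves the claim, and it shows that the $\gamma_n$ determine $K$. A value of $\gamma_n$ is attained if and only if the solution \eqref{eq:sol} lies in $\cP^{\circ}$. Together with Proposition~\ref{prop:red}, this proves (i).

\medskip

\noindent\textsc{Step 3: The strongly nonlinear range.} Give an element of $\cB^{\circ}$ or $\hP^{\circ}$ of degree $n$ and length $N$ the weight $n - 3N + 3$. This weight is additive under the bracket. Since $\ad X_u$ raises the length by one, a flow is strongly nonlinear exactly when $L$ has only non-positive weights. In that case the same is true of $M$, of $K$ and of the $\gamma_n$. For a component of $\gamma_n$ of degree $d$ we have $N = \lceil n/2\rceil - 1 - d$. Its weight is non-positive exactly in the range of (ii).

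Conversely, choose the $\gamma_n$ in this range, and suppose that $K_{<n}$ has been constructed with non-positive weights. A term of $o_{ij}$ coming from a bracket with components of lengths $N_1,\ldots,N_r$ has length $j + 1 + \sum_k(N_k - 1)$. The variable $s_j$ has length $-j$. So the weights in \eqref{eq:sol} are weights of $\gamma_n$ or sums of earlier weights, and they are non-positive.

On the other hand, a monomial $u_1^{-i}u_2^{-j}\prod_{k \geq 3}u_k^{e_k}$ of $\cN^{\circ}$ satisfies
\begin{equation}
\label{eq:weight}
\text{degree} - 3\cdot\text{length} = 2i + j + \sum_{k \geq 3}(k-3)e_k \geq 3.
\end{equation}
Hence $K_n$ has zero image in $\cN^{\circ}$, that is, $K_n \in \cP^{\circ}$. By induction we obtain a solution of \eqref{eq:fixed}, and $e^{\ad K}X_u$ is strongly nonlinear. This proves (ii).

\medskip

\noindent\textsc{Step 4: The tau-symmetric case.} The hypothesis of (iii) implies $P_2 = 0$. We use the Lie algebras
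\[
\prod_{n \geq 3}\eps^n\cF_{n-1}^{\circ}\quad\subset\quad\prod_{n \geq 3}\eps^n\cG_{n-1}^{\circ}
\]
for the Poisson bracket, and we fix a complement $\mathfrak{p}$ that is homogeneous for degree and length. By Theorem~\ref{thm:BR}(b) and Lemma~\ref{lem:hod}, the argument of Step 1 applies. It identifies the classes of special deformations with $P_2 = 0$ with the $K \in \mathfrak{p}$ such that every $e^{\ad K}h_j^0$ has coefficients in $\cF$.

Now \eqref{eq:rec} is an equation in $\cP/\partial\cP$. By Lemma~\ref{lem:res} it is equivalent to the equation on residues, which is solved by \eqref{eq:sol} for $i = 1$. The free constant $\gamma_n$ lies in the part of degree $n - 2$ of $\C[\Delta^{\pm 1},\bt]$. This part is zero for odd $n$, and it is $\C[\bk]^*$ for $n = 2g$.

The Poisson bracket raises the total degree by one and lowers the total length by two. So the additive weight of a functional of degree $n - 1$ and length $N$ is $n - 3N + 6$. The hypothesis of (iii) says that all weights are non-positive. For $n = 2g$ and $N = g - 1 - d$ this means $3d \leq g - 9$. As in Step 3, the recursion preserves this condition. If a residue $\phi$ satisfies it, then $\phi\,u_2/u_1$ lies in $\cP^{\circ}$ by \eqref{eq:weight}. So the recursion is never obstructed, which proves (iii). \qed

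\medskip

For example, take $g \geq 9$ and let the only non-zero invariant be the one of \eqref{eq:ex}. We obtain a non-trivial tau-symmetric hierarchy with
\[
h_1 = \int\Big(\frac{u^3}{6} + \eps^{2g}u_2^g\Big)\dd x + O(\eps^{4g}).
\]

\subsection{Consequences for non-invertible theories}

Let $g \geq 2$, and let $c \in H^{\mathrm{even}}(\Mbar_g)$ restrict to zero on the separating boundary divisors. Over $\C[\eta]/(\eta^2)$, we obtain a partial CohFT with $\alpha = 0$ by taking $1$ in genus zero, the pullbacks of $\eta c$ in genus $g$, and $0$ in all other genera. Its DR Hamiltonian \cite{BDGR,BR} is $h_1^0 + \eta\,\eps^{2g}P_c$. The coefficients of $P_c$ are universal linear combinations of the integrals
\begin{equation}
\label{eq:DR}
\int_{\Mbar_{g,n+1}}\lambda_g\,c\,\psi_1\,\mathrm{DR}_g(a_0,\ldots,a_n).
\end{equation}
Universality to first order is the statement that every element of $\sT_{2g}^{\tau}$ is the class of some $P_c$.

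\begin{corollary}
\label{cor:FZ}
If universality to first order holds in genus $g$, then $\FZ_g$ contains all relations among $\kappa$-classes on $\M_g$, both in cohomology and in Chow.
\end{corollary}

\begin{proof}
The class $\lambda_gc$ restricts to zero on every boundary divisor. By \cite[Corollaire 8.2.8]{Del}, the kernel of $H^*(\Mbar_g) \to H^*(\M_g)$ is spanned by pushforwards from these divisors. So the pairing of a class with $\lambda_gc$ depends only on its restriction to $\M_g$.

The pushforward of $\psi_1\mathrm{DR}_g$ to $\Mbar_g$ is tautological \cite{FP}. Hence $P_c$ is a linear function of the form that $\lambda_gc$ induces on the tautological cohomology $RH^*(\M_g)$. The hypothesis then gives $\dim\sT_{2g}^{\tau} \leq \dim RH^*(\M_g)$. By Theorem~\ref{thm:A}, the surjections
\[
\C[\bk]/\FZ_g \longrightarrow R^*(\M_g) \longrightarrow RH^*(\M_g)
\]
must be isomorphisms.
\end{proof}

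The relations $\FZ_g$ are known to be complete for $g \leq 23$ by computations of Faber, and for $g = 25$ by work of Pixton, see \cite{Fab,Pix26}. In these genera Theorem~\ref{thm:A} gives $\sT_{2g}^{\tau} \cong R^*(\M_g)^*$.

The obvious choices for $c$ are the products of $\lambda_{g-1}$ with $\kappa$-polynomials. By \eqref{eq:DR}, the deformations they produce span a space of dimension at most that of the Gorenstein quotient of $R^*(\M_g)$. Since $R^*(\M_{25})$ is not Gorenstein \cite{Pix26}, some first-order deformation of order $\eps^{50}$ does not arise in this way.

\section{{\Large Application: polynomial Birkhoff invariants}}
\label{S5}

\subsection{Non-degenerate critical points}

Let $m \geq 2$, and let $\Delta$ now denote the Hessian determinant of $H$ at the origin. For $\Delta \neq 0$, we extend \eqref{eq:t} by
\[
\int e^{-H/z}\,\dd y_1\cdots\dd y_m = \frac{(2\pi z)^{m/2}}{\sqrt{\Delta}}\,\exp\Big(-\sum_{k \geq 1}t_kz^k\Big).
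\]
The $t_k$ are invariant under changes of variables with Jacobian $1$. By Wick's formula they are polynomials in the Taylor coefficients of $H$ and in $\Delta^{-1}$.

\begin{lemma}
\label{lem:vey}
The functions $\Delta,t_1,t_2,\ldots$ are algebraically independent, and $\mathsf{Inv}_m \subset \C[\Delta^{\pm 1},\bt]$.
\end{lemma}

\begin{proof}
By Vey's isochoric Morse lemma \cite{Vey}, a change of variables with Jacobian $1$ takes any germ with $\Delta \neq 0$ to a normal form $\sum_{k \geq 1}a_k\rho^k$, where $\rho = \frac12\sum_i y_i^2$. On normal forms we have $\Delta = a_1^m$ and
\[
t_k = \frac{\Gamma(\frac m2 + k + 1)}{\Gamma(\frac m2)}\,\frac{a_{k+1}}{a_1^{k+1}} + \Big(\text{a polynomial in } \frac{a_2}{a_1^2},\ldots,\frac{a_k}{a_1^k}\Big).
\]
This proves the independence.

If $\zeta^m = 1$, the substitution $\rho \mapsto \zeta\rho$ is induced by an element of $\mathrm{SL}_m$, namely a scalar composed if necessary with a reflection. So an element of $\mathsf{Inv}_m$ restricts to a polynomial in the $a_k$ that is fixed by $a_k \mapsto \zeta^ka_k$. Such a polynomial lies in the ring generated by $a_1^{\pm m}$ and the $a_k/a_1^k$, which is $\C[\Delta^{\pm 1},\bt]$.
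\end{proof}

\subsection{Proof of Theorem~\ref{thm:D}}

The ring $\mathsf{Inv}_m$ is stable under rescaling of $y$ and of $H$. By Lemma~\ref{lem:vey}, it is therefore spanned by those functions
\[
\phi = \Delta^g\,\ell(e^{\bt\cdot\bk}),\qquad g \in \mathbb{Z},\quad \ell \in \C[\bk]_d^*,
\]
that are polynomial. Rescaling $y$ shows that $g \geq 1$ unless $\phi$ is constant.

Write $\sR(\sigma)$ for the value of $\sR_{g,d}(\sigma,0)$ at $\psi = 0$. At $\psi = 0$ we have $\sR_{g,d}(\sigma,1) = -\sR(\sigma)$, and $\sR_{g,d}(\sigma,a) = 0$ for $a \geq 3$. By \eqref{eq:range}, the image of $\FZ_{g,1}$ in $\C[\bk]_d$ is thus spanned by the $\sR(\sigma)$ with $|\sigma| < 3d - g$. We must show that $\phi$ is polynomial if and only if $\ell$ vanishes on these elements.

Whenever $\Delta$ and $\bt$ are given by \eqref{eq:foldt} with $p_a = \delta^aq_a$, we have
\begin{equation}
\label{eq:key2}
\phi = \frac{2^g\,576^{-d}}{b_0^{2g}\,(1 - p_1)}\,\sum_{\sigma}\delta^{\,g - 3d + |\sigma|}\,q^{\sigma}\,\ell\big(\sR(\sigma)\big).
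\end{equation}

Suppose first that $\phi$ is polynomial. Take a fold centred at its critical point $X = \delta$, and add $\frac12(y_2^2 + \cdots + y_m^2)$. The Taylor coefficients of this family are regular in $\delta$, so \eqref{eq:key2} is regular for every fold. Considering the smallest $|\sigma|$ with $\ell(\sR(\sigma)) \neq 0$, as in the proof of Theorem~\ref{thm:A}, we obtain the required vanishing.

Conversely, assume this vanishing. The function $\phi$ is rational on a finite-dimensional space of polynomials $H$, and it is regular outside the irreducible hypersurface $\Delta = 0$. It suffices to prove that $\phi$ is holomorphic near one point of this hypersurface. We choose a point with an $A_2$ singularity.

By the versality theorem \cite{AGV}, every nearby $H$ takes the form
\[
\frac{X^3}{3} - \tau X + \frac12\sum_{i = 2}^{m}W_i^2 + \text{constant}
\]
in coordinates that depend holomorphically on $H$. The origin is a critical point. So its coordinates are $W = 0$ and $X = \delta$, where $\delta$ is holomorphic in $H$ and $\tau = \delta^2$.

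Express the volume form in these coordinates, and perform the Gaussian integration in $W$. Then divide repeatedly by $X^2 - \delta^2$ and integrate by parts, as in Lemma~\ref{lem:airy}. By Weierstrass division, the normalised integral becomes $\sum_a\delta^ab_aB_a(\theta)$, where each $b_a$ is holomorphic in $H$ and $b_0$ does not vanish. So the formulae for $\Delta$ and $\bt$ in \eqref{eq:foldt} hold, and hence so does \eqref{eq:key2}. By assumption no negative power of $\delta$ occurs in it. Therefore $\phi$ is holomorphic near the chosen point, and it is a polynomial. \qed

\end{document}
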